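\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\hh}{\hat h}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\im}{Im}

\title[The Lehmer Problem over Function Fields]{The Lehmer Problem over Function Fields for Abelian Varieties with Big Monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

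\begin{document}

\begin{abstract}
The abelian Lehmer conjecture predicts that a non-torsion point of degree $d$ on a simple abelian variety of dimension $g$ has N\'eron--Tate height $\gg d^{-1/g}$. We prove the bound $\gg_\varepsilon d^{-1/g-\varepsilon}$ for every abelian variety of dimension $g\geq2$ over a complex function field whose monodromy group has finite index in the integral symplectic group. The exponent $1/g$ is optimal.

A point of smaller height defines an almost invariant subset of the real torus $\T^{2g}$. We show that such a set lies near a sparse union of torsion subgroups. The positivity of the Hodge bundle then forces the point to be torsion.
\end{abstract}
\maketitle

\section{Introduction}
This paper contains a lower bound for heights and a stability theorem for toral automorphisms on which the bound rests. They are presented in that order.

\subsection{Points of Small Height}
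\subsubsection{The Abelian Lehmer Conjecture}
Let $K$ be a number field or the function field of a complex curve. Let $A/K$ be a geometrically simple abelian variety of dimension $g$, non-isotrivial in the second case. Denote by $\hh$ the N\'eron--Tate height of a symmetric ample line bundle $L$. The following conjecture goes back to Masser \cite{Mas} and David--Hindry \cite{DH}. For function fields see \cite{LS}.

\begin{conj}\label{conj}
There is $c>0$ such that $\hh(P)\geq c\,[K(P):K]^{-1/g}$ for every non-torsion $P\in A(\bar K)$.
\end{conj}

No smaller exponent is possible: dividing a fixed non-torsion point by $n$ gives a point of degree $\ll n^{2g}$ and height $\asymp n^{-2}$.

\subsubsection{Previous Results}
Write $d=[K(P):K]$. Over number fields David and Hindry \cite{DH} proved the conjecture up to logarithms when $A$ has complex multiplication. Mello \cite{Mel} recently obtained $d^{-1-o(1)}$ for elliptic curves with a supersingular prime. Both proofs use a lift of Frobenius. For general $A$ there is Masser's bound $d^{-2g-1}(\log d)^{-2g}$, cf.\ \cite[\S1]{Loo}.

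Over complex function fields Silverman \cite{Sil} proved $\hh(P)\gg d^{-2}$ for elliptic curves. Looper and Silverman \cite{LS} obtained this exponent conditionally for certain abelian surfaces. In arbitrary dimension Looper \cite{Loo} proved $\hh(P)\gg d^{-2g-3}(\log d)^{-2g}$ when $A$ has a place of stable bad reduction. If there is no such place, the integrality of intersection numbers gives $\hh(P)\gg d^{-1}$. The Lang--Silverman bounds of Looper--Yap \cite{LY} and Gao--Gu \cite{GG} address the complementary question of uniformity in $A$.

\subsubsection{Big Monodromy}
\begin{defi}
Let $K$ be a complex function field and spread $A$ out to an abelian scheme $\A\to S$ over a smooth base. We say that $A$ has \emph{big monodromy} if the image of $\pi_1(S)$ has finite index in the group of automorphisms of $H_1(\A_b,\Z)$ preserving the polarization.
\end{defi}

This holds for the Jacobian of $y^2=x^{2g+1}+x+t$ over $\C(t)$, by A'Campo's theorem \cite{AC}. It also holds for the universal family over a moduli space of polarized abelian varieties with level structure, and for its restriction to a general complete intersection curve. Our main result is Conjecture \ref{conj} up to $\varepsilon$ for all such varieties.

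\begin{thm}\label{thm:main}
Let $K$ be the function field of a complex curve and let $A/K$ have dimension $g\geq 2$ and big monodromy. For every $\varepsilon>0$ there is $c=c(A,L,\varepsilon)>0$ such that every non-torsion $P\in A(\bar K)$ satisfies
\[
\hh(P)\geq c\,[K(P):K]^{-1/g-\varepsilon}.
\]
\end{thm}

\begin{cor}\label{cor:base}
The same holds over the function field of any polarized normal complex projective variety. In particular, it holds for the generic abelian variety of dimension $g\geq2$.
\end{cor}

We do not remove the $\varepsilon$, and the proof does not apply to monodromy groups of infinite index.

\subsection{Almost Invariant Subsets of the Torus}
Let $g\geq 2$ and $\T=\R^{2g}/\Z^{2g}$. Fix a finite index subgroup $\Gamma<\Sp_{2g}(\Z)$ and a finite symmetric generating set.

\begin{defi}
A finite set $X\subset\T$ is \emph{$(r,\eta)$-almost invariant} if its points are at least $r/\eta$ apart and, for each generator $\gamma$, all but $\eta|X|$ of them satisfy $\dist(\gamma x,X)\leq\eta r$.

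A \emph{torsion set} is a finite union $Y=\bigcup_{n\in\mathcal N}\T[n]$, given with its presentation. Its size is $\|Y\|=\sum_{n\in\mathcal N}n^{2g}$.
\end{defi}

\begin{thm}\label{thm:stability}
For all $\kappa,\kappa',\delta>0$ there is $\eta>0$ with the following property. Let $r<\eta$ and let $X$ be $(r,\eta)$-almost invariant with $|X|\leq r^{-2g+\kappa}$. Then there is a torsion set $Y$ with $\|Y\|\leq r^{-\kappa'}|X|$ such that all but $\delta|X|$ points of $X$ lie within $2r\log(1/r)$ of $Y$.
\end{thm}

Here $r$ may be nearly as large as the mean spacing $|X|^{-1/2g}$. This is the origin of the exponent $1/g$.

\subsection{Methods}
The conjugates of $P$ give $d$ points in a fiber $\A_b\simeq\T$. The monodromy permutes them up to an error $\hh(P)^{1/2}$. Gao--Habegger \cite{GH} and Cantat--Gao--Habegger--Xie \cite{CGHX} used the Betti map and monodromy qualitatively, to prove the geometric Bogomolov conjecture. Our proof first shows by rigidity that mass accumulates along torsion multisections, and then excludes this. The same division of labor appears in Khayutin's work on CM torsion points \cite{Kh}, with different tools in both steps.

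\subsubsection*{Rigidity}
The theorem of Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM} detects torsion points with an unspecified exponent. To reach the mean spacing we prove a spectral gap for $\Gamma$ acting on the integer vectors in a shell. It is a discrete version of the local spectral gap that originates with Margulis, cf.\ \cite{BIS}. A bilinear estimate then recovers $Y$ from the Fourier transform of $X$.

\subsubsection*{Repulsion}
The normal bundle of a torsion multisection is negative, so no other curve should stay close to it. The difficulty is that $Y$ may have polynomially many components. We construct one quasi-plurisubharmonic function with poles along all of them, from the sections of a line bundle that vanish on $Y$. It is estimated by peak sections, as in \cite{Tian}, and a dimension count.

\subsection{Organization of the Paper}\hfill\\
In \S\ref{sec:prelim} we attach an almost invariant measure to a point of small height.\\
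In \S\ref{sec:stability} we prove Theorem \ref{thm:stability}.\\
In \S\ref{sec:structure} we decompose the measure into clusters and approximate it by a torsion set.\\
In \S\ref{sec:green} we construct the quasi-plurisubharmonic function.\\
In \S\ref{sec:proof} we prove Theorem \ref{thm:main} and Corollary \ref{cor:base}.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notations}
\begin{enumerate}
\item We set $G=\Sp_{2g}(\R)$, $e(t)=e^{2\pi it}$ and $dd^c=\frac{i}{2\pi}\partial\dbar$. The principal congruence subgroup of level $q$ is $\Gamma(q)$. Every finite index subgroup of $\Sp_{2g}(\Z)$ contains one \cite{BMS}.
\item Measures on $\T$ are identified with periodic measures on $\R^{2g}$.
\item $W$ is the $L^1$-Wasserstein distance between probability measures on $\T$. If $E^s$ is the $s$-neighborhood of $E$ then
\begin{equation}\label{eq:W}
\nu'(E)\leq\nu(E^s)+W(\nu,\nu')/s .
\end{equation}
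\end{enumerate}

\subsection{Standing Assumptions}\label{sec:standing}
It suffices to prove Theorem \ref{thm:main} after a finite extension of $K$, an isogeny and a change of $L$. We therefore assume that $L$ is a principal polarization, that $A$ is semistable and that the monodromy group is $\Gamma=\Gamma(q)$. Let $\pi\colon\A\to S$ be the abelian scheme, where $S$ is the complement of at least three points in a projective curve $\bar S$.

Give $S$ its hyperbolic metric. The curvature $\omega_S$ of the canonical bundle $K_S$ is a positive multiple of the area form. Fix $b_*\in S$ and let $S(\ell)$ be the closed ball of radius $\ell$ around it. The complement of $S(\ell)$ has area $\ll e^{-\ell}$.

Fix $0<\kappa<1$. Suppose there is a sequence $r\to0$, and for each term a non-torsion point $P$ of degree $d$, such that
\begin{equation}\label{eq:standing}
d\leq r^{-2g+\kappa},\qquad \hh(P)\leq r^{2+2\kappa}.
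\end{equation}
We shall derive a contradiction. Taking $r=\min(r_0,d^{-1/(2g-\kappa)})$ with $r_0$ small then gives $\hh(P)\gg d^{-(2+2\kappa)/(2g-\kappa)}$, which is the theorem. Asymptotic notation refers to this sequence, and $R=1/r$. Let $C$ be the normalization of $S$ in $K(P)$ and $\sigma\colon C\to\A$ the map defined by $P$.

\subsection{The Betti Form}
On the universal cover $\mathbb D$ of $S$ we have a period matrix $\tau$, and $\A_b=\C^g/(\Z^g+\tau(b)\Z^g)$. Writing $z=x_1+\tau x_2$ identifies each fiber with $\T$. The \emph{Betti leaves} $x=\mathrm{const}$ are holomorphic sections. The curvature of the canonical metric on $L$ is the semipositive Betti form
\[
\omega={}^t dx_1\wedge dx_2=dd^c\big(2\pi\,{}^t(\im z)(\im\tau)^{-1}\im z\big).
\]
By \cite[Theorem B]{GV},
\begin{equation}\label{eq:height}
\int_C\sigma^*\omega=d\,\hh(P).
\end{equation}

The Hodge norm on $\Lie\A$ is $|z|_H^2={}^t\bar z(\im\tau)^{-1}z$. A real translation of $\tau$ and a real linear change of $z$ preserve the potential of $\omega$ and the Hodge norm. They allow us to assume $\tau=iI$ at any given point, and holomorphic maps from $\mathbb D$ to the Siegel space with $\tau(0)=iI$ form a compact family. Hence the local geometry is uniformly bounded over $S$. In particular, $\log|z|_H$ is uniformly Lipschitz along Betti leaves and $dd^c\log\det\im\tau=O(\omega_S)$.

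\begin{lem}\label{lem:negative}
There are a Finsler metric $\|\cdot\|$ on $\Lie\A$ and a K\"ahler form $\varpi$ on $\bar S$ such that
\[
dd^c\log\|z\|^2\geq\pi^*\varpi,\qquad \big|\log(\|z\|/|z|_H)\big|\ll1+\dist(\pi(z),b_*).
\]
\end{lem}
\begin{proof}
The Hodge bundle of the semistable model over $\bar S$ is the direct sum of an ample bundle and a unitary local subsystem of $R^1\pi_*\C$. This is the Fujita decomposition, see \cite[Proposition 4.10]{Kol} and \cite{CD}. The monodromy is irreducible, so the Hodge bundle is ample. A positively curved metric on its tautological line bundle gives $\|\cdot\|$ and the first inequality. Near a puncture with coordinate $t$, the Hodge norm differs from a smooth norm by at most a power of $\log(1/|t|)$ \cite{Sch}. This gives the second inequality.
\end{proof}

\subsection{Almost Invariance}
For $b\in\mathbb D$ let $x_1(b),\dots,x_d(b)\in\T$ be the images of the points of $C$ above $b$, with multiplicity. Put $\mu_b=\frac1d\sum_i\delta_{x_i(b)}$.

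\begin{lem}\label{lem:almost}
There are a constant $c_0$ and, for each $P$, a measure $\mu=\mu_{b_0}$ such that for every disc $\Delta\Subset\mathbb D$ and every $\gamma\in\Gamma$
\[
\int_\Delta W(\mu_b,\mu)\,db\ll_\Delta r^{1+\kappa},\qquad W(\gamma\mu,\mu)\ll\|\gamma\|^{c_0}r^{1+\kappa}.
\]
\end{lem}
\begin{proof}
The pull-back of $dx_1+\tau\,dx_2=dz-d\tau\,x_2$ to $C$ has type $(1,0)$. Thus over $\Delta$ the form $\sigma^*\omega$ is comparable to the Dirichlet energy density of the Betti coordinates. By \eqref{eq:height} and Cauchy--Schwarz, $\int_\Delta\frac1d\sum_i|\nabla x_i(b)|\,db\ll_\Delta r^{1+\kappa}$. The integral of the same function along a segment $[b,b']$ avoiding the branch points bounds $W(\mu_b,\mu_{b'})$. Hence $\iint_{\Delta\times\Delta}W(\mu_b,\mu_{b'})\ll_\Delta r^{1+\kappa}$.

Choose $b_0$ so that the first claim holds for one fixed disc. It then holds for all discs by the triangle inequality. The map $b\mapsto\mu_b$ is equivariant, so the second claim follows for generators. It follows in general because the word length of $\gamma$ is $\ll1+\log\|\gamma\|$ \cite{LMR}.
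\end{proof}

\section{Stability of Finite Orbits}\label{sec:stability}
In this section we prove Theorem \ref{thm:stability}. It is enough to consider a sequence of non-empty sets $X$ with $r<\eta\to0$ and to show that $o(|X|)$ points are exceptional. Composing nearest point maps shows that for each fixed $\gamma\in\Gamma$ the sets $\gamma X$ and $X$ can be matched with displacement $o(r)$, up to $o(|X|)$ points. So we may assume $\Gamma=\Gamma(q)$. Put
\[
f(\xi)=\sum_{x\in X}e(-\xi\cdot x)\quad(\xi\in\Z^{2g}),\qquad \mathcal E=R^{2g}|X|,\qquad\theta=r^{2g}|X|\leq r^\kappa .
\]

\subsection{A Local Spectral Gap}
\begin{lem}\label{lem:sieve}
Fix $c\geq1$.
\begin{enumerate}
\item For $w$ in a fixed compact subset of $G$, eventually $\sum_{|w\xi|\leq cR}|f(\xi)|^2\ll_c\mathcal E$. The constant does not depend on the compact set.
\item For fixed $\gamma\in\Gamma$ we have $\sum_{|\xi|\leq cR}|f(\gamma\xi)-f(\xi)|^2=o(\mathcal E)$.
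\end{enumerate}
\end{lem}
\begin{proof}
Majorize the ball by a Schwartz function with compactly supported Fourier transform and apply Poisson summation. By separation only the diagonal terms survive, which gives (1). The same bound holds for sums over $X$ or ${}^t\gamma X$ with coefficients $c_x$, with $\sum|c_x|^2$ in place of $|X|$.

Now $f(\gamma\xi)$ is the Fourier transform of ${}^t\gamma X$, and ${}^t\gamma\in\Gamma$. The unmatched points contribute $o(\mathcal E)$. For a matched point with displacement $v_x=o(r)$, expand $e(-\xi\cdot v_x)-1$ in a power series and apply the bound to each term.
\end{proof}

The stabilizer $H<G$ of $e_1$ is the semidirect product of $H_0=\Sp_{2g-2}(\R)$ and a Heisenberg group. It contains the lattice $\Gamma_H=\Gamma\cap H$.

\begin{lem}\label{lem:gap}
There is a compact set $Q_0\subset H_0$ such that $\|F\|^2\ll\int_{Q_0}\|hF-F\|^2dh$ for all $F\in L^2(H/\Gamma_H)$ of mean zero.
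\end{lem}
\begin{proof}
We must show that $H_0$ has no almost invariant vectors of mean zero, cf.\ \cite[Appendix G]{BHV}. If $g\geq3$ then $H_0$ has property (T), and $H_0$-invariant vectors are constant by Mautner's lemma.

Let $g=2$. The functions invariant under the Heisenberg group form $L^2$ of a congruence quotient of $\SL_2(\R)$, which has a spectral gap. The complement has two parts. On the first the center acts trivially, and we get a representation of $\SL_2(\R)\ltimes\R^2$ without $\R^2$-invariant vectors. Its restriction to $\SL_2(\R)$ is tempered. On the second the center has no invariant vectors. By the Stone--von Neumann theorem this part is a sum of two tensor products, each with a Weil representation as a factor. So a dense set of vectors has matrix coefficients in $L^5(\SL_2(\R))$, cf.\ \cite{BH}. Neither part has almost invariant vectors.
\end{proof}

\begin{prop}\label{prop:invariant}
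There is a $\Gamma$-invariant function $a$ on $\Z^{2g}$ with
\[
\sum_{R/2\leq|\xi|\leq2R}|f(\xi)-a(\xi)|^2=o(\mathcal E).
\]
\end{prop}
\begin{proof}
Let $\Xi$ be the quotient of $G\times(\Z^{2g}\setminus0)$ by $(w\gamma,\xi)\sim(w,\gamma\xi)$, with the product of Haar and counting measure. The left action of $G$ preserves this measure, and the map $p(w,\xi)=w\xi/R$ is equivariant. Let $\mathcal V=\{1/3\leq|v|\leq3\}$. For $v\in\mathcal V$ choose $w_v\in G$, bounded and measurable in $v$, with $w_ve_1=v$.

The $G$-orbits in $\Xi$ correspond to the $\Gamma$-orbits $o$ in $\Z^{2g}\setminus0$. The group $\Sp_{2g}(\Z)$ normalizes $\Gamma$ and is transitive on primitive vectors. So each $G$-orbit is $G/\Gamma_H$, with $p(w)=nwe_1/R$ where $n=\gcd\xi$. Its fiber over $v$ is $w_vtH/\Gamma_H$, where $t$ is the diagonal element that commutes with $H_0$ and scales $e_1$ by $R/n$. Therefore $w_vH_0w_v^{-1}$ acts on every such fiber as $H_0$ acts on $H/\Gamma_H$.

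Fix a compact symmetric set $Q\subset G$ containing all the sets $w_vQ_0w_v^{-1}$. Take it so large that, uniformly for $v\in\mathcal V$, the image of Haar measure on $Q$ under $u\mapsto uv$ dominates a multiple of Lebesgue measure on $\mathcal V$. Fix a small identity neighborhood $O\subset G$. Given $\epsilon>0$, choose a fundamental domain $\mathcal F$ for $G/\Gamma$ and a relatively compact set $\mathcal F_0$ with $O\subset\mathcal F_0\subset\mathcal F$, such that $\{w\in\mathcal F: Qw\not\subset\mathcal F_0\Gamma\}$ has measure at most $\epsilon$. Define $F(w,\xi)=f(\xi)1_{\mathcal F_0}(w)$ for $w\in\mathcal F$.

Let $u$ be either a fixed element of $Q$, or the transformation that acts over $v$ by $w_vhw_v^{-1}$ for a fixed $h\in Q_0$. Both preserve the measure. We claim that
\begin{equation}\label{eq:Fu}
\int_{p^{-1}\mathcal V}|F\circ u-F|^2\ll(\epsilon+o(1))\mathcal E .
\end{equation}
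Write $uw=w'\gamma$ with $w,w'\in\mathcal F$. If both $w$ and $w'$ lie in $\mathcal F_0$, then $\gamma$ belongs to a fixed finite set and Lemma \ref{lem:sieve}(2) applies. If exactly one of them does, then that one lies in the exceptional set of measure $\epsilon$. We use it as the variable of integration and apply Lemma \ref{lem:sieve}(1). This proves the claim.

Let $\bar F(o,v)$ be the mean of $F$ on the fiber. By \eqref{eq:Fu} and Lemma \ref{lem:gap}, $\int_{p^{-1}\mathcal V}|F-\bar F|^2\ll(\epsilon+o(1))\mathcal E$. Taking means commutes with $G$, so \eqref{eq:Fu} also holds for $\bar F$. Averaging it over $u\in Q$ shows that $\bar F(o,v)$ differs by the same error from its mean $a(o)$ over $v\in\mathcal V$. Restrict to $w\in O$ and let $\epsilon\to0$ slowly.
\end{proof}

\subsection{Recovering the Torsion Set}
Set $a=0$ on the orbits that miss the shell $R/2\leq|\xi|\leq2R$. For primitive $\zeta$ put $a_n(\zeta)=a(n\zeta)$. This depends only on $\zeta\bmod q$. Let $b(n)=n^{-2g}\max|a_n|$, which vanishes for $n>2R$. An orbit with greatest common divisor $n$ that meets the shell has $\gg(R/n)^{2g}$ points in it. Hence
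\begin{equation}\label{eq:b}
\sum_n n^{2g}b(n)^2\ll|X|.
\end{equation}
Call $n$ \emph{large} if $b(n)>r^{\kappa'/3}$. Fix an integer $m>4g/\kappa$ and write $a=a^\sharp+\sum_{l=0}^m a^{(l)}$ according to $n=\gcd\xi$. Here $a^\sharp$ collects the large $n$, and $a^{(l)}$ the remaining $n\in[R^{l/m},R^{(l+1)/m})$.

Fix Schwartz functions $\phi_0,\dots,\phi_{m+1}$ on $\R^{2g}$ with $\phi_i(0)=1$ and $\hat\phi_i$ supported in $1/2<|v|<2$. We require that vectors from different supports are never parallel. For a function $c$ on $\Z^{2g}$ put
\[
\Phi_ic(x)=R^{-2g}\sum_\xi c(\xi)\hat\phi_i(\xi/R)e(\xi\cdot x).
\]
If $c$ is the Fourier transform of a measure $\nu$, then $\Phi_ic(x)=\int_{\R^{2g}}\phi_i(R(x-y))\,d\nu(y)$.

\begin{lem}\label{lem:large}
There is a torsion set $Y$ with $\|Y\|\leq r^{-\kappa'}|X|$ such that
\[
\int_{\dist(x,Y)>r\log R}|\Phi_ia^\sharp|^2=o(\theta).
\]
\end{lem}
\begin{proof}
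Let $k!$ be the largest factorial not exceeding $\log R$, and let $Y$ be the union of $\T[k!\,n]$ over large $n$. The bound for $\|Y\|$ follows from \eqref{eq:b}. Define
\[
a'(\xi)=\sum_{\substack{n\text{ large},\ n\mid\xi\\ \gcd(\xi/n,\,k!)=1}}a_n(\xi/n \bmod q).
\]
The term indexed by $n$ is periodic modulo $k!\,n$, so $a'$ is the Fourier transform of a measure on $Y$.

Group the terms by $j=\gcd(\xi/n)$. The terms with $j=1$ give $a^\sharp$, and all others have $j>k$. By \eqref{eq:b}, the terms with a given $j$ have $\ell^2$-norm $\ll(c/j)^g\mathcal E^{1/2}$ on $|\xi|\leq cR$, for every $c>0$. As $g\geq2$, it follows that $\|\Phi_i(a'-a^\sharp)\|_2^2=o(\theta)$ and $\sum_{|\xi|\leq cR}|a'|^2\ll c^{2g}\mathcal E$.

Now truncate $\phi_i$ smoothly to the ball of radius $\log R$. By the last bound and Parseval's identity, this changes $\Phi_ia'$ by $o(\theta^{1/2})$ in $L^2$. The new function is supported within $r\log R$ of $Y$.
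\end{proof}

\begin{lem}\label{lem:small}
For $i\neq j$ and every $l$ we have $\|\Phi_ia^{(l)}\cdot\Phi_ja^{(l)}\|_2^2=o(\theta)$.
\end{lem}
\begin{proof}
The left side is $\ll R^{-8g}\sum\prod_{s=1}^4n_s^{2g}b(n_s)$. The sum is over solutions of
\[
n_1\zeta_1+n_2\zeta_2=n_3\zeta_3+n_4\zeta_4
\]
with $n_s$ occurring in $a^{(l)}$, $\zeta_s$ primitive and $|n_s\zeta_s|\leq2R$, such that both pairs $\zeta_1,\zeta_2$ and $\zeta_3,\zeta_4$ are linearly independent. The four vectors span a space of dimension $3$ or $2$.

\emph{Dimension $3$.} Fix the $n_s$ and let $n_0$ be their greatest common divisor. Each of the $2g$ coordinates gives a vector of length $\ll R$ in the lattice
\[
\Big\{t\in\prod_s n_s\Z: t_1+t_2=t_3+t_4\Big\}.
\]
This lattice has rank $3$ and covolume $\asymp n_1n_2n_3n_4/n_0$. The $2g$ vectors span its real span, so it has $\ll R^3n_0/(n_1n_2n_3n_4)$ vectors of length $\ll R$. These solutions therefore contribute
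\[
\ll R^{-2g}\sum_{n_0}n_0^{2g}\Big(\sum_{n_0\mid n}b(n)\Big)^4,
\]
where $n$ is not large. Split the inner sum dyadically and apply H\"older's inequality. Since $n_0^{2g}(n/n_0)^3\leq n^{2g}$, the divisor bound and \eqref{eq:b} give
\[
\ll R^{-2g+o(1)}\sum_n n^{2g}b(n)^4\ll r^{2\kappa'/3-o(1)}\theta .
\]

\emph{Dimension $2$.} By symmetry and the inequality $2st\leq s^2+t^2$ we may replace the summand by $(n_1n_2)^{4g}b(n_1)^2b(n_2)^2$. The integers $n_3,n_4$ are determined by $n_1,n_2$ and the $\zeta_s$.

The $\zeta_s$ have length at most $Z=2R^{1-l/m}$. They lie in a primitive rank $2$ lattice with successive minima $\lambda_1\leq\lambda_2\leq Z$. In each dyadic range there are $\ll(\lambda_1\lambda_2)^{2g}$ such lattices, and each contains $\ll(Z^2/\lambda_1\lambda_2)^4$ quadruples. As $2g\geq4$, there are $\ll Z^{4g}\log^2R$ quadruples in all. By \eqref{eq:b}, $\sum n^{4g}b(n)^2\ll R^{2g(l+1)/m}|X|$ over the relevant $n$. The contribution is thus $\ll R^{4g/m}\theta^2\log^2R=o(\theta)$.
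\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stability}]
Let $X'$ consist of the points of $X$ at distance more than $2r\log R$ from $Y$. Let $E$ be the union of the balls of radius $cr$ around them, for a small fixed $c$. Then $E$ has measure $\asymp r^{2g}|X'|$, and by separation $|\Phi_if|\geq1/2$ on $E$ for all $i$.

By Proposition \ref{prop:invariant} and Lemma \ref{lem:large}, outside a subset of $E$ of measure $o(\theta)$ we have $|\sum_l\Phi_ia^{(l)}|\geq1/4$ for all $i$. There are more indices $i$ than indices $l$. So at each such point there are $i\neq j$ and $l$ with $|\Phi_ia^{(l)}\cdot\Phi_ja^{(l)}|\gg1$. By Lemma \ref{lem:small}, $E$ has measure $o(\theta)$. Hence $|X'|=o(|X|)$.
\end{proof}

\section{Structure of Points of Small Height}\label{sec:structure}
We return to the measure $\mu$ of Lemma \ref{lem:almost}. To apply Theorem \ref{thm:stability} we first show that $\mu$ consists of tight, well separated clusters.

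\subsection{Clusters}
\begin{lem}\label{lem:random}
For every $\Lambda\geq1$ there is a random element $\gamma\in\Gamma$ with $\|\gamma^{\pm1}\|\ll\Lambda$ such that
\[
\mathbb P\big(|\gamma^{\pm1}v|\leq\epsilon\Lambda|v|\big)\ll\epsilon^g\qquad(v\neq0,\ \epsilon>0).
\]
\end{lem}
\begin{proof}
Let $t=\mathrm{diag}(\Lambda I_g,\Lambda^{-1}I_g)$. Fix a compact left $\mathrm U(g)$-invariant set $Q\subset G$ whose image covers more than half of $G/\Gamma$. The triples $(w,w',\gamma)\in Q\times Q\times\Gamma$ with $tw=w'\gamma$ have total Haar measure $\asymp1$. Choose one at random. Then $w$ and $w'$ have bounded densities.

If $|\gamma v|\leq\epsilon\Lambda|v|$, then the first $g$ coordinates of $wv/|wv|$ are $O(\epsilon)$. This has probability $\ll\epsilon^g$ because $\mathrm U(g)$ is transitive on the sphere. For $\gamma^{-1}$ use $w'$ and the last $g$ coordinates.
\end{proof}

\begin{defi}
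Given a scale $s\leq1$ and $M\geq2$ put
\[
m(x)=\mu\{y:|y-x|\leq s/M\},\qquad\alpha(x)=\mu\{y:s/M<|y-x|\leq Ms\}.
\]
A scale $s=s(r)$ is \emph{regular} if for all $M,\delta$ there is $c$ such that eventually
\begin{equation}\label{eq:regular}
\alpha(x)\leq cs^{2g}+\delta m(x)
\end{equation}
outside a set of $\mu$-measure $\delta$. For a measure $\nu$ on $\T$ and $V\subset\R^{2g}$ we write $\nu^{(2)}(V)=\int_\T\nu(x+V)\,d\nu(x)$.
\end{defi}

\begin{lem}\label{lem:pairs}
Let $s$ be regular. For all $M,\delta$ there is eventually a restriction $\nu$ of $\mu$, of mass at least $1-\delta$, with
\[
\nu^{(2)}\{s/M\leq|v|\leq Ms\}\ll_{M,\delta}s^{2g}.
\]
If $s=r$, the left side may be taken to vanish.
\end{lem}
\begin{proof}
Assume $\delta<1/2$ and restrict $\mu$ to the atoms satisfying \eqref{eq:regular} with $4M$ in place of $M$. The atoms with $\delta m(x)\leq cs^{2g}$ have $\alpha(x)\leq2cs^{2g}$, so pairs involving one of them contribute $\ll s^{2g}$. For $s=r$ there are no such atoms, as $m(x)\geq1/d$.

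All other atoms have $\alpha(x)<m(x)$. If two of them were at a distance in $[s/M,Ms]$, we would get $m(y)\leq\alpha(x)<m(x)$, and likewise $m(x)<m(y)$.
\end{proof}

\begin{prop}\label{prop:regular}
The scale $r$ is regular.
\end{prop}
\begin{proof}
Let $\Lambda=R^{1/j}$ for a fixed integer $j>c_0/\kappa$. The scale $1$ is regular. It suffices to show that $s\geq r$ is regular whenever $\Lambda s$ is.

Fix $M,\delta$, then a small $\epsilon>0$, then a large $M'$. Let $\nu$ be given by Lemma \ref{lem:pairs} at scale $\Lambda s$ with parameters $M',\epsilon$. Let $\gamma$ be the random element of Lemma \ref{lem:random}. By Lemma \ref{lem:almost}, $W(\gamma\mu,\mu)=o(s)$. So all but $o(1)$ of the mass of $\gamma\nu$ can be moved by $o(s)$ to give a measure $\nu_\gamma\leq\mu$.

Let $V_\gamma$ be the set of $v$ with $s/M<|v|\leq Ms$ and $|\gamma^{-1}v|\geq\epsilon\Lambda|v|$. A pair in $\nu_\gamma$ with difference in $V_\gamma$ comes from a pair in $\nu$ whose difference $v'$ satisfies
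\[
\Lambda s/M'\leq|v'|\leq M'\Lambda s,\qquad|\gamma v'|\leq2Ms.
\]
Given the first condition, the second has probability $\ll_{M,M'}\Lambda^{-2g}$. Hence
\begin{equation}\label{eq:typical}
\mathbb E\int\nu_\gamma(x+V_\gamma)\,d\nu_\gamma(x)\ll_{M,\epsilon}s^{2g}.
\end{equation}

For any measure $\lambda$ on $\T$, a partition into cubes of diameter about $s/M$ shows that
\[
\int\frac{\lambda\{y:|y-x|\leq Ms\}}{m(x)}\,d\mu(x)\ll_M\lambda(\T).
\]
Apply this to $\mu-\nu_\gamma$ and to $\mu$. A fixed vector of the annulus lies outside $V_\gamma$ with probability $\ll\epsilon^g$, so
\begin{equation}\label{eq:atypical}
\mathbb E\int\frac{\alpha(x)-\nu_\gamma(x+V_\gamma)}{m(x)}\,d\mu(x)\ll_M\epsilon+o(1).
\end{equation}
By \eqref{eq:typical}, \eqref{eq:atypical} and Markov's inequality, \eqref{eq:regular} fails on a set of measure $O_{M,\epsilon}(1/c)+O_M(\epsilon/\delta)+o(1)$. This is less than $\delta$ if $\epsilon$ is small and $c$ is large.
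\end{proof}

\subsection{Approximation by a Torsion Set}
\begin{prop}\label{prop:structure}
Let $\kappa'>0$. Along a subsequence there are $p>0$ and torsion sets $Y$ with $\|Y\|\ll r^{-\kappa'}d$ such that
\begin{enumerate}
\item the $3r\log R$-neighborhood of $Y$ has $\mu$-measure at least $p$;
\item any union of at most $r^{3\kappa'}\|Y\|$ balls of radius $r$ has $\mu$-measure $o(1)$.
\end{enumerate}
\end{prop}
\begin{proof}
Apply Proposition \ref{prop:regular} and Lemma \ref{lem:pairs} with $M\to\infty$ and $\delta\to0$ slowly. Up to mass $o(1)$, the measure $\mu$ is carried by clusters of diameter at most $r/M$ and mutual distance at least $Mr$. Let $X$ contain one point of each cluster, and let $w(x)$ be the mass of that cluster.

For a generator $\gamma$ let $\tilde\gamma x$ be the point of $X$ within $\eta r$ of $\gamma x$, if there is one. Here $\eta\to0$ slowly, and $w(\tilde\gamma x)=0$ if there is no such point. Since $W(\gamma\mu,\mu)=o(r)$, we have $\sum_x(w(x)-w(\tilde\gamma x))_+=o(1)$. For $X_t=\{x:w(x)>t\}$ this says that
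\[
\int_0^\infty\#\{x\in X_t:\tilde\gamma x\notin X_t\}\,dt=o(1),\qquad\text{while}\quad\int_0^\infty|X_t|\,dt\leq1 .
\]
Hence $X_t$ is $(r,o(1))$-almost invariant for all $t$ outside a set of $|X_t|\,dt$-measure $o(1)$. Also $|X_t|\leq\min(d,1/t)$. Theorem \ref{thm:stability} gives torsion sets $Y_t$, possibly empty, with $\|Y_t\|\leq r^{-\kappa'}/t$ and $\int E(t)\,dt=o(1)$. Here $E(t)$ counts the points of $X_t$ at distance more than $2r\log R$ from $Y_t$.

For $j\geq1$ choose $t_j\in[2^{-j-1},2^{-j}]$ minimizing $E$. Then $\sum_j2^{-j}E(t_j)=o(1)$. A point with $2^{-j}<w(x)\leq2^{1-j}$ lies in $X_{t_j}$. Let $Y(t)$ be the union of the $Y_{t_j}$ with $2^{1-j}>t$. Then $\|Y(t)\|\ll r^{-\kappa'}/t$, and up to mass $o(1)$ the clusters heavier than $t$ lie within $3r\log R$ of $Y(t)$.

Consider the thresholds $r^{-i\kappa'}/(2d)$ for $i\geq0$. Every cluster is heavier than the first, and none is heavier than the $i$-th when $i>2g/\kappa'$. Pass to a subsequence along which the total mass above each threshold converges. Let $t$ be the last threshold with a positive limit $2p$, and put $Y=Y(t)$. Then (1) holds.

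The clusters heavier than $r^{-\kappa'}t$ have total mass $o(1)$, and a ball of radius $r$ meets at most one cluster. So a union as in (2) has measure at most $r^{2\kappa'}t\|Y\|+o(1)=o(1)$.
\end{proof}

\section{A Potential with Poles along a Torsion Set}\label{sec:green}
We now regard a torsion set $Y$ as the curve $\bigcup_n\A[n]$, which is finite and \'etale over $S$. For $x\in\A$ let $d_Y(x)$ be the Hodge distance from $x$ to $Y$ within its fiber. For $y\in Y_b$ let $\lambda(y)$ be the Hodge distance from a lift of $y$ to the nearest other point of $\exp^{-1}(Y_b)\subset\Lie\A_b$. The function $\log\lambda$ is uniformly Lipschitz on $Y$.

For positive integers $N,k$ put $\rho=N^{-1/2}$ and $\mathcal L=L^N\otimes\pi^*K_S^k$. The curvature of $\mathcal L$ is the K\"ahler form
\[
\Omega=N\omega+k\,\pi^*\omega_S .
\]

\begin{thm}\label{thm:green}
There are constants $k$ and $D$, depending only on $\A$, with the following property. Let $\ell\geq1$, let $N$ be large in terms of $\ell$, and let $Y$ be a torsion set. Put
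\[
\mathfrak a=\area\{y\in Y:\lambda(y)\leq D\rho\}+\rho\|Y\|.
\]
Then there are a function $\varphi\colon\A\to[-\infty,\infty)$ and a set $J\subset\A$ such that
\begin{enumerate}
\item $dd^c\varphi\geq-\Omega$ unless $\varphi\equiv-\infty$, and $\varphi(x)\leq O(1+\dist(\pi(x),b_*))$;
\item $J$ is a union of $O_\ell(\mathfrak a)$ balls of $\Omega$-radius $D$, centered over $S(\ell)$;
\item if $x\notin J$ lies over $S(\ell)$, then
\[
\varphi(x)=\begin{cases}O(1)&d_Y(x)\geq D\rho,\\ \log(d_Y(x)^2/\rho^2)+O(1)&d_Y(x)\leq\rho/D,\end{cases}
\]
and in the second case the nearest point $y\in Y$ has $\lambda(y)\geq3\rho$.
\end{enumerate}
The constants in (1) and (3) depend only on $\A$.
\end{thm}

\subsection{Local Models}
Put $\ell_\rho=\log(1/\rho)$. As $\pi_1(S)$ is residually finite, there is a finite Galois cover $S'\to S$ with injectivity radius at least $10$ over $S(\ell_\rho+1)$. For the rest of this section $\A$ and $Y$ are pulled back to $S'$.

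Let $V$ be the space of holomorphic sections of $\mathcal L$ that are square integrable for the volume form of $\Omega$. Let $V_Y$ be the subspace of those vanishing on $Y$. We define
\[
\varphi(x)=\log\sup\{|F(x)|^2:F\in V_Y,\ \|F\|\leq1\}.
\]
This is $\log\sum|F_j|^2$ for an orthonormal basis of $V_Y$, so $dd^c\varphi\geq-\Omega$. The function is Galois invariant and descends to the original family.

Near a Betti leaf $y(t)$ we use the chart $(t,\zeta)\mapsto y(t)+\exp(z)$ with $z=\rho\zeta$, normalized so that $\tau(0)=iI$. In it $L^N$ has a holomorphic frame of squared norm $\exp(-2\pi\,{}^t(\im\zeta)(\im\tau)^{-1}\im\zeta)$. For fixed $k$, the pulled back metrics therefore range over a compact family that does not depend on $N$.

On a bounded domain the chart has multiplicity at most $\exp O(1+\dist(\pi(x),b_*))$. So the submean inequality gives the upper bound in Theorem \ref{thm:green}(1). Over $S(\ell)$ the chart is injective for large $N$, and Cauchy's estimates give
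\begin{equation}\label{eq:upper}
e^{\varphi(x)}\ll_k\min(1,d_Y(x)^2/\rho^2).
\end{equation}

The volume form of $\Omega$ is a multiple of $\omega^g\wedge\pi^*\omega_S$, so its Ricci form is $O(\pi^*\omega_S)$. Thus $\Omega+\mathrm{Ric}\,\Omega\geq\Omega/2$ for large $k$. The manifold $\A$ is proper over a Stein curve, hence weakly pseudoconvex. Let $\Pi$ be the orthogonal projection onto $V$. H\"ormander's theorem \cite[VIII.6.5]{Dem} gives
\begin{equation}\label{eq:hormander}
\|s-\Pi s\|\ll\|\dbar s\|
\end{equation}
for compactly supported Lipschitz sections $s$, with an absolute constant.

Fix a smooth cutoff $\chi_0$ that equals $1$ on $[0,1/2]$ and vanishes beyond $1$. Let $u$ be a compactly supported section of $\mathcal L$ on a union of Betti leaves. Assume that the fiberwise balls of radius $\sqrt k\rho$ around its support are embedded and disjoint. Using the frame above, define
\[
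Eu(t,z)=u(t)\,\exp\Big(-\frac{\pi N}2\,{}^tz(\im\tau)^{-1}z\Big)\,\chi_0\Big(\frac{|z|_H}{\sqrt k\rho}\Big).
\]
Without the cutoff this is the unique fiberwise holomorphic extension of $u$ of norm $|u|e^{-\pi N|z|_H^2/2}$. So it does not depend on the chart. Measure $u$ by the area form $k\omega_S$. The following hold with constants independent of $k$.
\begin{enumerate}
\item[(E1)] $\|Eu\|\asymp\|u\|$.
\item[(E2)] $\langle F,Eu\rangle=c_k\int F\bar u$ for $F\in V$, where $c_k>0$ and the integral is over the leaves.
\item[(E3)] $\|\dbar Eu\|\ll k^{-1/2}(\|u\|+\|\dbar u\|)$, where $\dbar u$ is measured in the hyperbolic metric.
\end{enumerate}
Indeed, (E1) is a Gaussian integral and (E2) is the mean value property in the fibers. For (E3), a unit covector from $S$ has $\Omega$-norm $\asymp k^{-1/2}$. The $\dbar$-derivative of the exponent is such a covector times $O(N|z|_H^2)$. The differential of the cutoff has $\Omega$-norm $\ll k^{-1/2}$.

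\subsection{The Dimension Count}
Choose a uniformly Lipschitz, Galois invariant function $\chi\colon Y\to[0,1]$. We require that it vanishes where $\lambda\leq3\sqrt k\rho$ and outside $S(\ell_\rho+1)$, and that it equals $1$ at the points over $S(\ell_\rho)$ with $\lambda\geq6\sqrt k\rho$. If $D\geq6\sqrt k$ then
\[
\mathfrak a':=\area\{\chi\neq1\}\ll\mathfrak a\deg(S'/S).
\]
Let $U$ be the space of holomorphic sections of $\mathcal L|_Y$ whose norm grows at most polynomially in $\im t$ in each cusp $\{\im t>1\}/\Z$ of $Y$. By the submean bound above, restriction maps $V$ to $U$.

\begin{lem}\label{lem:U}
The space $U$ is finite dimensional. It has a Galois invariant subspace $U_1$ of codimension $\ll_k\mathfrak a'$ whose elements are square integrable and satisfy $\|\chi u\|\geq\|u\|/2$.
\end{lem}
\begin{proof}
The bundle $L|_Y$ is flat. So in a cusp $u=\sum c_\alpha e(\alpha t)\,dt^k$, with $\alpha\geq0$ in a fixed class modulo $1$. Let $U_0$ be defined by $c_\alpha=0$ for $\alpha<1$ in every cusp. The cusps $\{\im t>1\}/\Z$ are disjoint, have equal area, and lie where $\chi=0$ because their injectivity radius is small. Hence $U_0$ has codimension $\ll\mathfrak a'$.

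For $u\in U_0$ we have $|u|\ll_k\|u\|<\infty$ everywhere. Outside the cusps this is the submean inequality, since the injectivity radius there is bounded below in terms of the systole of $S$. Inside them it follows from the maximum principle for $e(-t)\sum c_\alpha e(\alpha t)$.

Consequently $U_0$ is finite dimensional, and the form $u\mapsto\int_{\chi\neq1}|u|^2$ on $U_0$ has trace $\ll_k\mathfrak a'$. Let $U_1$ be spanned by its eigenvectors with eigenvalue at most $1/4$.
\end{proof}

For $u\in U_1$, properties (E1), (E3) and \eqref{eq:hormander} give
\begin{equation}\label{eq:V1}
\|E(\chi u)-\Pi E(\chi u)\|\ll k^{-1/2}\|E(\chi u)\|.
\end{equation}
So for large $k$ the space $V_1=\Pi E(\chi U_1)$ has the same dimension as $U_1$. By (E2) it is orthogonal to $V_Y$. On the other hand, $V_Y$ has codimension at most $\dim U$. We obtain a Galois invariant orthogonal decomposition
\begin{equation}\label{eq:decomposition}
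V=V_Y\oplus V_1\oplus V_2,\qquad\dim V_2\ll_k\mathfrak a'.
\end{equation}
Let $\beta=\sum|F_j|^2$ for an orthonormal basis of $V_2$. This function descends to the original family, where its integral is $\ll_k\mathfrak a$.

\subsection{Peak Sections}
\begin{proof}[Proof of Theorem \ref{thm:green}]
Let $x$ lie over $S(\ell)$, and let $D_1$ be a large multiple of $\sqrt k$. We consider two cases. In the \emph{far case} $d_Y(x)\geq D_1\rho$, and we use the Betti leaf through $x$. In the \emph{near case} $x=y+\exp(z_0)$ with $y\in Y$, $\lambda(y)\geq D_1\rho$ and $0<|z_0|_H\leq\rho$, and we use the leaf through $y$.

Over the hyperbolic disc of radius $1$ around $\pi(x)$, the leaf stays at distance at least $3\sqrt k\rho$ from all other points of $\exp^{-1}Y$ and from its own lattice translates. In the far case the latter holds because $N$ is large in terms of $\ell$.

On this disc take the holomorphic section of $\mathcal L$ of norm $(1-|t|^2)^k$, and multiply it by a fixed radial cutoff. The resulting section $u_0$ satisfies $\|\dbar u_0\|\ll\|u_0\|$, uniformly in $k$. Put
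\[
s=Eu_0\quad\text{(far case)},\qquad s=\rho^{-1}\langle z,v\rangle_H\,Eu_0\quad\text{(near case)},
\]
where $v=z_0/|z_0|_H$ is constant in the chart. As in (E3), $\|\dbar s\|\ll k^{-1/2}\|s\|$. Apply the mean value property in the fibers and then in the disc. For $F\in V_Y$ it gives
\begin{equation}\label{eq:reproduce}
\frac{|\langle F,s\rangle|}{\|s\|}\asymp_k|F(x)|\quad\text{(far case)},\qquad\frac{|\langle F,s\rangle|}{\|s\|}\asymp_k\rho\,|\partial_vF(y)|\quad\text{(near case)}.
\end{equation}

We now decompose $s$ along \eqref{eq:decomposition}. Its distance from $V$ is $\ll k^{-1/2}\|s\|$ by \eqref{eq:hormander}. It is orthogonal to every $E(\chi u)$: in the far case the supports are disjoint, and in the near case the integrand is odd in $z$. So by \eqref{eq:V1} its projection to $V_1$ also has norm $\ll k^{-1/2}\|s\|$. Its projection to $V_2$ has squared norm at most $\|s\|^2\int_{\operatorname{supp}s}\beta$.

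Fix $k$ large. If $\int_{\operatorname{supp}s}\beta\leq1/4$, then the projection of $s$ to $V_Y$ has norm at least $\|s\|/2$. By \eqref{eq:reproduce} there is then a unit vector $F\in V_Y$ with $|F(x)|\gg1$ in the far case, and with $\rho|\partial_vF(y)|\gg1$ in the near case. In the near case Taylor's formula gives $|F(x)|\gg|z_0|_H/\rho$, provided $|z_0|_H\leq\rho/D$ with $D$ large. Together with \eqref{eq:upper} this is (3).

It remains to cover the excluded points in the original family. The support of $s$ lies in a ball of bounded $\Omega$-radius around $x$, which maps to that family with multiplicity $O_\ell(1)$. So if $\int_{\operatorname{supp}s}\beta>1/4$, a ball of bounded radius around $x$ has $\beta$-mass $\gg_\ell1$. If $\lambda(y)<D_1\rho$, then $y$ is the center of a unit disc in $Y$, of area $\gg_\ell1$, on which $\lambda\leq D\rho$. A maximal separated set of points of either kind thus has $O_\ell(\mathfrak a)$ elements. For large $D$, the balls of radius $D$ around them form the required set $J$.
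\end{proof}

\section{The Lower Bound for the Height}\label{sec:proof}
\subsection{Isolation of Torsion Points}
\begin{lem}\label{lem:isolation}
There is $\kappa_0>0$, depending only on $\kappa$ and $\A$, such that $\mathfrak a\ll r^{\kappa_0}\|Y\|$ whenever $\|Y\|\ll r^{-2g+\kappa/2}$ and $\rho\leq r\log^3R$.
\end{lem}
\begin{proof}
The difference map $\T[n]\times\T[n']\to\T[\operatorname{lcm}(n,n')]$ has fibers of size $\gcd(n,n')^{2g}$. So $\ll(snn')^{2g}$ pairs of distinct points in $\T[n]\times\T[n']$ are at distance at most $s$. Hence $\ll s^{2g}\|Y\|^2$ points of $Y\subset\T$ have another point of $Y$ within distance $s$.

For small $c>0$, every fiber over $S(c\log R)$ has Betti coordinates in which $|z|_H\gg R^{-\kappa/8g}|x|$. Taking $s\asymp\rho R^{\kappa/8g}$, we see that $\lambda\leq D\rho$ at $\ll r^{\kappa/5}\|Y\|$ points of such a fiber. The rest of $Y$ has area $\ll r^c\|Y\|$.
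\end{proof}

\subsection{Proof of the Main Theorem}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume \eqref{eq:standing}. Let $Y$ and $p$ be given by Proposition \ref{prop:structure} with $\kappa'=\min(\kappa/2,\kappa_0/4)$. By the pigeonhole principle we can choose $N$ so that $r\log^2R\leq\rho\leq r\log^3R$ and
\begin{equation}\label{eq:annulus}
\mu\{x:\rho/M\leq\dist(x,Y)\leq M\rho\}=o(1)\qquad\text{for every fixed }M.
\end{equation}
Fix a large $\ell$ and apply Theorem \ref{thm:green}. From here on implied constants are independent of $\ell$ unless indicated, while the terms $o(1)$ may depend on it. Put
\[
Z=J\cup\{\rho/D\leq d_Y\leq D\rho\}\cup\pi^{-1}(S\setminus S(\ell)).
\]
Let $Z^+$ be the neighborhood of $Z$ of a small fixed $\Omega$-radius. We take the radius so small that the neighborhood of the middle set lies in $\{\rho/2D\leq d_Y\leq2D\rho\}$. Since $\Omega$ has uniformly bounded local geometry, there is a smooth $\psi\colon\A\to[0,1]$ that vanishes near $Z$, equals $1$ outside $Z^+$, and satisfies $|dd^c\psi|\ll\Omega$. Write $\psi=\psi_1+\psi_2$, where $\psi_1$ is supported in $\{d_Y<\rho/D\}$ and $\psi_2$ in $\{d_Y>D\rho\}$. We pull back all functions and forms to $C$ by $\sigma$.

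\emph{The mass of the excluded set.} We claim that
\begin{equation}\label{eq:Z}
\int_{C\cap Z^+}\Omega\ll d\,(e^{-\ell}+o(1)).
\end{equation}
By \eqref{eq:height} and \eqref{eq:standing}, $\int_CN\omega\leq dr^{2\kappa}$. The part of $C$ outside $S(\ell-1)$ has area $\ll de^{-\ell}$. To bound the remaining area we use Betti coordinates over a disc $\Delta\Subset\mathbb D$ depending on $\ell$. By Lemma \ref{lem:almost} and \eqref{eq:W} we may replace $\mu_b$ by $\mu$, at the cost of enlarging sets by $r$.

The annulus then contributes $o(d)$ by \eqref{eq:annulus}. The neighborhood of $J$ lies over $O_\ell(\mathfrak a)$ balls of radius $O_\ell(\rho)$ in $\T$. By Lemma \ref{lem:isolation} these are eventually covered by at most $r^{3\kappa'}\|Y\|$ balls of radius $r$. They contribute $o(d)$ by Proposition \ref{prop:structure}(2). This proves \eqref{eq:Z}.

In the same way, Proposition \ref{prop:structure}(1) and the relation $r\log R=o(\rho)$ give, together with \eqref{eq:Z},
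\begin{equation}\label{eq:gain}
\int_C\psi_1\,\pi^*\varpi\geq d\Big(p\int_{\bar S}\varpi-O(e^{-\ell})-o(1)\Big).
\end{equation}

\emph{Stokes' formula.} Since $P$ is not torsion, $C$ meets $Y$ in finitely many points. By \eqref{eq:gain} and Theorem \ref{thm:green}(3), $\varphi$ is therefore not identically $-\infty$ on the connected curve $C$. So $dd^c\varphi+\Omega$ is a positive measure on $C$, and $\int_C\Omega<\infty$.

Near a puncture of $C$, the mean of $\varphi$ on the circle of radius $e^{-T}$ is at most $O(\log T)$. Its derivative in $T$ has a limit, which must then be non-positive. Hence
\begin{equation}\label{eq:stokes}
\int_Cdd^c\varphi\leq0 .
\end{equation}

On the support of $\psi_1$ write $x=y+\exp(z)$, with $y$ the nearest point of $Y$. Then $z$ is a holomorphic map to $\Lie\A$. Put $\varphi_0=\log(\|z\|^2/\rho^2)$. By Lemma \ref{lem:negative} and Theorem \ref{thm:green}(3), $dd^c\varphi_0\geq\pi^*\varpi$ and $|\varphi-\varphi_0|\ll\ell$ there. On the support of $\psi_2$ we have $|\varphi|\ll1$. Integration by parts gives
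\[
\int_Cdd^c\varphi\geq\int_C\psi_1\,\pi^*\varpi+\int_C(\varphi-\varphi_0)\,dd^c\psi_1+\int_C\varphi\,dd^c\psi_2-\int_C(1-\psi)\,\Omega .
\]
The last three integrands vanish outside $Z^+$ and are $O(\ell\,\Omega)$. Combining this with \eqref{eq:Z}, \eqref{eq:gain} and \eqref{eq:stokes}, and letting $r\to0$, we get $p\ll\ell e^{-\ell}$. As $p>0$ does not depend on $\ell$, this is false for large $\ell$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:base}]
Let $K=\C(B)$, where $B$ is embedded by a multiple of its polarization. Let $k_0$ be a countable algebraically closed field over which $B$, $A$ and $L$ are defined. Fix a curve $B_1\subset B$ cut out by general hyperplanes, with coefficients algebraically independent over $k_0$. By the Lefschetz theorem for fundamental groups, $A|_{B_1}$ has big monodromy.

A given non-torsion point $P$ is defined over a finitely generated extension $k_1$ of $k_0$. Conjugating $P$ by an element of $\mathrm{Aut}(\C/k_0)$ changes neither its degree nor its height. So we may assume that the coefficients remain algebraically independent over $k_1$. Restriction to $B_1$ then preserves the degree of $P$ and the Weil heights of all its multiples, and the restricted point is not torsion. Apply Theorem \ref{thm:main} to $A|_{B_1}$.
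\end{proof}

\begin{thebibliography}{BFLM11}
\bibitem[A'C79]{AC} N.~A'Campo, \emph{Tresses, monodromie et le groupe symplectique}, Comment. Math. Helv. 54 (1979).
\bibitem[BMS67]{BMS} H.~Bass, J.~Milnor and J.-P.~Serre, \emph{Solution of the congruence subgroup problem for $\SL_n$ $(n\geq3)$ and $\Sp_{2n}$ $(n\geq2)$}, Publ. Math. IH\'ES 33 (1967).
\bibitem[BHV08]{BHV} B.~Bekka, P.~de la Harpe and A.~Valette, \emph{Kazhdan's Property (T)}, Cambridge University Press, 2008.
\bibitem[BH11]{BH} B.~Bekka and J.-R.~Heu, \emph{Random products of automorphisms of Heisenberg nilmanifolds and Weil's representation}, Ergodic Theory Dynam. Systems 31 (2011).
\bibitem[BFLM11]{BFLM} J.~Bourgain, A.~Furman, E.~Lindenstrauss and S.~Mozes, \emph{Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus}, J. Amer. Math. Soc. 24 (2011).
\bibitem[BIS17]{BIS} R.~Boutonnet, A.~Ioana and A.~Salehi Golsefidy, \emph{Local spectral gap in simple Lie groups and applications}, Invent. Math. 208 (2017).
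\bibitem[CGHX21]{CGHX} S.~Cantat, Z.~Gao, P.~Habegger and J.~Xie, \emph{The geometric Bogomolov conjecture}, Duke Math. J. 170 (2021).
\bibitem[CD17]{CD} F.~Catanese and M.~Dettweiler, \emph{Answer to a question by Fujita on variation of Hodge structures}, Adv. Stud. Pure Math. 74 (2017).
\bibitem[DH00]{DH} S.~David and M.~Hindry, \emph{Minoration de la hauteur de N\'eron--Tate sur les vari\'et\'es ab\'eliennes de type C.M.}, J. Reine Angew. Math. 529 (2000).
\bibitem[Dem12]{Dem} J.-P.~Demailly, \emph{Complex Analytic and Differential Geometry}, 2012.
\bibitem[GG26]{GG} Z.~Gao and K.~Gu, \emph{Uniformity in rational torsion and small points on abelian varieties}, arXiv:2608.22285.
\bibitem[GH19]{GH} Z.~Gao and P.~Habegger, \emph{Heights in families of abelian varieties and the geometric Bogomolov conjecture}, Ann. of Math. 189 (2019).
\bibitem[GV19]{GV} T.~Gauthier and G.~Vigny, \emph{The geometric dynamical Northcott and Bogomolov properties}, arXiv:1912.07907.
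\bibitem[Kha21]{Kh} I.~Khayutin, \emph{Equidistribution on Kuga--Sato varieties of torsion points on CM elliptic curves}, J. Eur. Math. Soc. 23 (2021).
\bibitem[Kol87]{Kol} J.~Koll\'ar, \emph{Subadditivity of the Kodaira dimension: fibers of general type}, Adv. Stud. Pure Math. 10 (1987).
\bibitem[Loo24]{Loo} N.~Looper, \emph{Arakelov--Green's functions for dynamical systems on projective varieties}, arXiv:2404.06981.
\bibitem[LS21]{LS} N.~Looper and J.~Silverman, \emph{A Lehmer-type height lower bound for abelian surfaces over function fields}, arXiv:2108.09577.
\bibitem[LY26]{LY} N.~Looper and J.~W.~Yap, \emph{Uniform boundedness of small points on abelian varieties over function fields}, arXiv:2603.23396.
\bibitem[LMR00]{LMR} A.~Lubotzky, S.~Mozes and M.~S.~Raghunathan, \emph{The word and Riemannian metrics on lattices of semisimple groups}, Publ. Math. IH\'ES 91 (2000).
\bibitem[Mas84]{Mas} D.~Masser, \emph{Small values of the quadratic part of the N\'eron--Tate height on an abelian variety}, Compositio Math. 53 (1984).
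\bibitem[Mel26]{Mel} J.~Mello, \emph{An elliptic Lehmer bound of exponent one at a supersingular prime}, arXiv:2611.32749.
\bibitem[Sch73]{Sch} W.~Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).
\bibitem[Sil24]{Sil} J.~Silverman, \emph{A Lehmer-type lower bound for the canonical height on elliptic curves over function fields}, arXiv:2402.14771.
\bibitem[Tia90]{Tian} G.~Tian, \emph{On a set of polarized K\"ahler metrics on algebraic manifolds}, J. Differential Geom. 32 (1990).
\end{thebibliography}
\end{document}
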